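\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OK}{\ms O_K}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\frf}{frac}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
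\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\title{Local-global principles for torsors on curves over semi-global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{Mathematics Subject Classification} (2020): 11E72, 14G12, 20G15 (primary); 14H60, 14M17, 16K50 (secondary).}

\begin{document}

\begin{abstract}
We determine the obstruction to the local-global principle for torsors under split semisimple groups, over function fields of curves over semi-global fields of characteristic zero. It is the degree two Tate--Shafarevich group of the fundamental group. In particular, the principle holds for split simply connected groups, including $E_8$.
\end{abstract}

\maketitle

\section{Introduction}

When a field $E$ comes with a natural collection of overfields $E_w$, one would like to know which algebraic structures over $E$ are trivial as soon as they become trivial over each $E_w$. For torsors under an algebraic group $G$, the obstruction is the kernel $\Sha^1(E,G)$ of the map $H^1(E,G)\to\prod_w H^1(E_w,G)$. In this paper we compute this set when $G$ is split semisimple and $E=F(Y)$ is the function field of a curve over a semi-global field $F$. Equivalently, $E$ is the function field of a surface over a complete discretely valued field $K$.

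The model for such a computation is the case of a number field $E$. There $\Sha^1(E,G)$ is trivial for simply connected $G$, by theorems of Kneser, Harder and Chernousov (see \cite[Chapter~6]{PR94}). For a semisimple group with fundamental group $\mu$, it is in bijection with $\Sha^2(E,\mu)$ by \cite{San81}. For function fields of curves over number fields, Kato's principle for $H^3$ \cite{Kato} has been followed by principles for Witt groups \cite{PS96} and for simply connected classical groups \cite{PP03}.

Over semi-global fields, patching gives local-global principles for connected rational groups; see \cite{HHK09}, \cite{CPS12}, \cite{Meh19} and \cite{GP24}. For rational groups that are disconnected, the obstruction is carried by $H^1$ of the component group \cite{HHK15}. Much less is known in one more variable. Harbater, Krashen and Pirutka \cite{HKP} proposed that local-global principles should move up by one degree on passing from $F$ to $F(Y)$. They proved such a principle for $H^n(F(Y),\mu_m^{\otimes n-1})$, with $n\ge3$ and $m$ prime to the residue characteristic, if $Y=\mathbb P^1$ or if $K$ is a local field. In those cases one can deduce principles for some simply connected groups from the Rost invariant. That route does not reach $E_8$, where the Rost invariant can have a non-trivial kernel.

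We show that the expected shift in degree takes place for torsors, for every curve $Y$ and every residue field. The role of $H^1$ of the component group is taken by $H^2$ of the fundamental group. Namely, if $K$ has characteristic zero and $G$ is split semisimple with fundamental group $\mu$, then Theorem~\ref{main} says that the coboundary map is a bijection
\[\Sha^1(E,G)\xrightarrow{\ \sim\ }\Sha^2(E,\mu).\]
The right hand side can be non-zero (Example~\ref{tate}). It follows that the local-global principle holds for all quasi-split simply connected groups over $E$ (Corollary~\ref{quasisplit}). In these two statements the overfields are the completions at the rank one valuations. If the residue characteristic does not divide the order of the Weyl group of $G$, we show in Theorem~\ref{divisorial} that the divisorial discrete valuations suffice. Under the same hypothesis, Theorem~\ref{katotype} gives the principle in the form considered by Kato and in \cite{HKP}: for $G$ split and simply connected, the map $H^1(F(Y),G)\to\prod_v H^1(F_v(Y),G)$ has trivial kernel, where $v$ ranges over the divisorial valuations on $F$. We do not treat fields $K$ of positive characteristic.

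Our approach is modeled on the proof by de Jong, He and Starr \cite{dJHS} of Serre's Conjecture~II for split groups over complex surfaces; see also \cite{dJ04}, \cite{Lie08} and \cite{Zhu}. A point of a twisted flag variety over $F(Y)$ is viewed as an $F$-point of a space of sections. In \cite{dJHS} it is enough to know that a suitable space of sections is rationally connected. That is not enough over a semi-global field, where even torsors under simply connected groups can violate the local-global principle \cite{CHHKPS}. We prove instead that suitable spaces of sections are \emph{rational} over each patch, by adapting Perrin's towers of affine bundles (\cite{Per02}, \cite{PaPe}). We then show that this forces a rational point, by a version of the factorization argument of \cite{HHK09} that needs no group action. The passage to discrete valuations uses the method of loop torsors, as in \cite{Gil23} and \cite{GP23}.

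Section~\ref{setup} fixes notation and gives examples. Section~\ref{sections} contains the rationality results, over an arbitrary field of characteristic zero, and Section~\ref{patching} contains the patching argument. The local-global principles are proved in Section~\ref{results}, for rank one valuations in Section~\ref{rankone} and for discrete valuations in Section~\ref{discrete}.

\section{Set-up and first examples}\label{setup}

\begin{notation}
Throughout, $K$ is a complete discretely valued field of characteristic zero, with valuation ring $\OK$ and residue characteristic $p\ge0$. For a finitely generated extension $L/K$, let $\Sigma_L$ be the set of rank one valuations on $L$ whose valuation ring contains $\OK$. Let $\Omega_L\subseteq\Sigma_L$ be the set of \emph{divisorial} valuations, i.e.\ those given by codimension one points on normal proper models of $L$ over $\OK$. We write $L_v$ for the completion at $v$, and $L_v^h$ for the henselization.

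We fix a semi-global field $F$, i.e.\ the function field of a curve over $K$, and a smooth projective geometrically connected curve $Y$ over $F$. We set $E=F(Y)$. Every finitely generated extension of $K$ of transcendence degree two has this form. For an algebraic group $G$ over $E$, commutative if $i>1$, we set
\begin{align*}
\Sha^i(E,G)&=\ker\Bigl[H^i(E,G)\to\prod_{w\in\Sigma_E}H^i(E_w,G)\Bigr],\\
\Sha^i_E(E,G)&=\ker\Bigl[H^i(E,G)\to\prod_{w\in\Omega_E}H^i(E_w,G)\Bigr],\\
\Sha^i_F(E,G)&=\ker\Bigl[H^i(E,G)\to\prod_{v\in\Omega_F}H^i(F_v(Y),G)\Bigr].
\end{align*}
The last two are the obstructions studied in \cite{HKP}. Classes in $\Sha^i(E,G)$ are called \emph{locally trivial}.
\end{notation}

Reductive groups are assumed connected. A split group $G$ is regarded as defined over $\Z$, with a chosen maximal torus and Borel subgroup $B$, and simple roots are numbered as in Bourbaki. Let $P\subseteq G$ be a standard parabolic subgroup with Levi subgroup $M$, and let $L$ be a field. We recall that $H^1(L,M)\to H^1(L,G)$ is injective, and that a class $\xi$ is in the image if and only if the twisted variety ${}_\xi(G/P)$ has an $L$-point. In particular, $\xi$ is trivial if and only if ${}_\xi(G/B)$ has an $L$-point.

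Split reductive groups are rational varieties. So the following one-variable principle is a special case of the main theorem of \cite{Meh19}.

\begin{thm}[Mehmeti]\label{mehmeti}
Let $L$ be the function field of a smooth projective curve over a field $k$ that is complete for a rank one valuation. Let $G$ be a split reductive group. A class in $H^1(L,G)$ is trivial if it is trivial over $L_u$ for every rank one valuation $u$ on $L$ that either extends the valuation of $k$ or is trivial on $k$.
\end{thm}

The same statement is false in two variables.

\begin{example}\label{tate}
Let $X_i=\Gm/q_i^{\Z}$, $i=1,2$, be Tate curves over $K$ that are not isogenous over $\bar K$, and let $E=K(X_1\times X_2)$. The double cover $\Gm/q_i^{2\Z}\to X_i$ is a topological covering, so its class $\chi_i\in H^1(X_i,\Z/2\Z)$ is trivial at each valuation in $\Sigma_{K(X_i)}$. Let $\theta=\chi_1\cup\chi_2\in H^2(E,\mu_2)$. The geometric N\'eron--Severi group of $X_1\times X_2$ is generated by the two factors. So $\theta\ne0$, by the K\"unneth formula and the Kummer sequence.

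The class $\theta$ is trivial at each $w\in\Sigma_E$ that is non-trivial on $K(X_1)$. Any other $w$ is discrete, with residue field $L$ finite over $K(X_1)$. There $\theta$ is unramified, and its image in $\Br(L)$ is zero by Theorem~\ref{mehmeti} for $\PGL_2$. Thus $\Sha^2(E,\mu_2)$ and $\Sha^1(E,\PGL_2)$ are non-trivial.
\end{example}

\begin{example}\label{line}
Let $E=F(t)$. A class in $\Sha^2(E,\mu_m)$ is unramified on $\mathbb P^1_F$ and vanishes at $t=0$, so it is zero. On the other hand $\Sha^2_F(E,\mu_m)\neq0$ for $m>1$ prime to $p$, by \cite[Theorem~5.2(b)]{HKP}. So the overfields $F_v(Y)$ can detect strictly less than the completions of $E$.
\end{example}

\section{Sections of bundles over curves}\label{sections}

In this section only, $Y$ is a smooth projective geometrically connected curve of genus $g$ over an arbitrary field $L$ of characteristic zero. An $L$-scheme is called \emph{rational} if it is geometrically integral (in particular non-empty) and birational over $L$ to an affine space.

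Let $\mc X\to Y$ be smooth and quasi-projective, with relative tangent bundle $T$, and let $\Sec(\mc X)$ be its scheme of sections. A geometric point $\sigma$ of $\Sec(\mc X)$ is \emph{$m$-free} if $H^1(\sigma^*T(-D))=0$ for every effective divisor $D$ of degree at most $m$, including $D=0$. By semicontinuity and deformation theory, these points form a smooth open subscheme $\Sec^m(\mc X)$, with tangent space $H^0(\sigma^*T)$ at $\sigma$. Its formation commutes with extension of $L$.

\begin{lemma}\label{general}
Suppose that $L$ is algebraically closed, that $\mc X\to Y$ has irreducible fibers, and that $m\ge1$.
\begin{enumerate}
\item\label{general a} If $\mc Z\subset\mc X$ is closed of codimension at least two, then the sections that miss $\mc Z$ form a dense open subset of $\Sec^m(\mc X)$.
\item\label{general b} Let $\mc N$ be a vector bundle on $Y$ with $h^1(\mc N)\le m$. Let $\mc K$ be a subbundle of its pullback to $\mc X$, with quotient $\mc V$. Suppose that for each $y\in Y(L)$ the subspaces $\mc K_x$, $x\in\mc X_y(L)$, span $\mc N_y$. Then the sections $\sigma$ with $H^1(\sigma^*\mc V)=0$ form a dense open subset of $\Sec^m(\mc X)$.
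\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions are open. For (\ref{general a}), the evaluation map $\Sec^m(\mc X)\times Y\to\mc X$ is smooth, because $H^1(\sigma^*T(-y))=0$ for all $y$. So the preimage of $\mc Z$ has codimension at least two, and its projection to $\Sec^m(\mc X)$ is nowhere dense.

For (\ref{general b}), let $H=H^0(\mc N^\vee\otimes\omega_Y)$, which has dimension at most $m$. By Serre duality, $H^1(\sigma^*\mc V)$ is dual to the space of those $\eta\in H$ that vanish on $\sigma^*\mc K$. If $\eta\ne0$, then over all but finitely many $y$ there is a point $x$ such that $\eta$ does not vanish on $\mc K_x$. So we can successively choose points $x_1,\dots,x_r$ over distinct points $y_1,\dots,y_r$, with $r\le m$, such that no non-zero $\eta\in H$ vanishes on all the $\mc K_{x_i}$. The tuples $(x_i)$ with this property form a dense open subset of the irreducible variety $\prod\mc X_{y_i}$. The evaluation map $\Sec^m(\mc X)\to\prod\mc X_{y_i}$ is smooth, so the preimage of this subset is dense. Each $\sigma$ in that preimage has $H^1(\sigma^*\mc V)=0$.
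\end{proof}

\subsection{Cones over flag varieties}

Let $G$ be split, simply connected and almost simple, and let $\alpha$ be a simple root. Let $V$ be the irreducible representation whose highest weight is the fundamental weight $\omega_\alpha$, and let $v_0\in V$ be a highest weight vector. Let $\Gamma\subseteq\GL(V)$ be generated by the scalars and the image of $G$. The orbit $C=\Gamma v_0$ is the punctured affine cone over $G/P_\alpha$, where $P_\alpha$ is the maximal parabolic subgroup attached to $\alpha$.

We call $(G,\alpha)$ \emph{admissible} if it appears in the first column of the following table.
\[
\begin{array}{l|c|c|c}
(G,\alpha)&\beta&(G',\alpha')&\gamma\\ \hline
(A_n,\alpha_n),\ n\ge1&&&\\
(A_n,\alpha_r),\ r<n&\alpha_n&(A_{n-1},\alpha_r)&\\
(B_n,\alpha_1),\ n\ge3&\alpha_n&(A_{n-1},\alpha_1)&\alpha_{n-1}+2\alpha_n\\
(C_n,\alpha_2),\ n\ge3&\alpha_n&(A_{n-1},\alpha_2)&\\
(D_n,\alpha_r),\ n\ge4,\ r<n&\alpha_n&(A_{n-1},\alpha_r)&\\
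(E_6,\alpha_1)&\alpha_6&(D_5,\alpha_1)&\\
(E_6,\alpha_2)&\alpha_6&(D_5,\alpha_4)&\\
(E_7,\alpha_1)&\alpha_7&(E_6,\alpha_1)&\\
(E_8,\alpha_8)&\alpha_1&(D_7,\alpha_1)&\text{highest root of }E_7\\
(F_4,\alpha_1)&\alpha_4&(B_3,\alpha_1)&\alpha_2+2\alpha_3+2\alpha_4
\end{array}
\]
In the first row, $C=V\smallsetminus\{0\}$. In each other row, $\beta\neq\alpha$ is a simple root, and deleting $\beta$ from the Dynkin diagram gives the admissible pair $(G',\alpha')$. Write $V',\Gamma',C'$ for the objects attached to that pair. The coefficient $s$ of $\beta$ in the highest root is $2$ in the rows where a root $\gamma$ is listed, and is $1$ otherwise. The table is chosen so that the following holds:
\begin{equation}\label{star}
\text{for $1\le j\le s$, some root has $\beta$-coefficient $j$ and $\alpha$-coefficient $0$.}
\end{equation}
Indeed, we may take the root $\beta$ for $j=1$, and $\gamma$ for $j=2$.

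Let $Q=M\ltimes N\subset\Gamma$ be the parabolic subgroup opposite to the standard one attached to $\beta$. Let $N_j\subseteq N$ be generated by the root groups of $\beta$-coefficient at most $-j$, and set $\mathfrak n_j=N_j/N_{j+1}$ for $1\le j\le s$. This is a vector group on which $Q$ acts by conjugation through $M$, and it is an irreducible $M$-module \cite{ABS}. The depth of a weight $\lambda$ of $V$ is the $\beta$-coefficient of $\omega_\alpha-\lambda$. The quotient of $V$ by the weight spaces of positive depth is $V'$. The group $N$ acts trivially on $V'$, and $M$ acts through a surjection $M\to\Gamma'$.

The tower in the next lemma is of the kind introduced in \cite{Per02}. For curves of higher genus we also need the spanning property in its last sentence.

\begin{lemma}\label{tower}
The orbit $Qv_0$ is open in $C$, with complement of codimension at least two. There are $Q$-equivariant morphisms
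\[Qv_0=C^{(s)}\to\dots\to C^{(1)}\to C^{(0)}=C'\]
and equivariant subbundles $\mc K_j\subseteq\mathfrak n_j\times C'$, such that $C^{(j)}\to C^{(j-1)}$ is an equivariant torsor under the pullback of the vector bundle $\mathfrak n_j/\mc K_j$. The geometric fibers of $\mc K_j$ span $\mathfrak n_j$.
\end{lemma}

\begin{proof}
The only opposite Bruhat cells of $G/P_\alpha$ of codimension at most one are those of $1$ and of the reflection $s_\alpha$. The group $Q$ contains the opposite Borel subgroup, the scalars, and a representative of $s_\alpha$. This gives the first assertion.

Let $Q_0$ be the stabilizer of $v_0$ in $Q$, and set $C^{(j)}=Q/Q_0N_{j+1}$. An element of $M$ fixes $v_0$ if and only if it fixes the image of $v_0$ in $V'$. So $Q_0N$ is the stabilizer of that image, and $C^{(0)}=C'$. The vector group $\mathfrak n_j$ acts on $C^{(j)}$, transitively on the fibers over $C^{(j-1)}$. The stabilizer of the base point is the image $\mathfrak k_j$ of $N_j\cap Q_0$, a linear subspace that is stable under $Q_0N$. The stabilizer of the translate of the base point by $q\in Q$ is $q\mathfrak k_jq^{-1}$. These subspaces form the required bundle $\mc K_j$ on $Q/Q_0N$.

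Root groups of $\alpha$-coefficient zero fix $v_0$, so $\mathfrak k_j\ne0$ by (\ref{star}). The fibers of $\mc K_j$ therefore span a non-zero submodule of $\mathfrak n_j$, which must be all of $\mathfrak n_j$.
\end{proof}

A $\Gamma$-torsor on $Y$ has an associated bundle $\mc C\to Y$ with fiber $C$. Since $\Gm$ is central in $\Gamma$, we may twist the torsor by a line bundle $\mc L$. We write $\mc C_{\mc L}$ for the resulting bundle.

\begin{prop}\label{rational}
Let $(G,\alpha)$ be admissible, and let $\mc C$ be associated to a $\Gamma$-torsor on $Y$ that is trivial over $L(Y)$. For every sufficiently large $m$ there is an integer $d$ such that $\Sec^m(\mc C_{\mc L})$ is rational over $L$, for every line bundle $\mc L$ on $Y$ of degree at least $d$.
\end{prop}

\begin{proof}
We use induction on the rank of $G$. In the first row of the table, $\mc C_{\mc L}$ is the complement of the zero section in $\mc E\otimes\mc L$, for a vector bundle $\mc E$ of rank at least two. Here $\sigma^*T=\mc E\otimes\mc L$. For $\deg\mc L$ large every section is $m$-free, and the nowhere vanishing sections form a non-empty open subset of $H^0(\mc E\otimes\mc L)$.

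Now consider another row. Since $\Gamma/Q$ is proper, a generic trivialization extends to a reduction of the torsor to $Q$, and this $Q$-torsor is trivial over $L(Y)$. Twist Lemma~\ref{tower} by this torsor and by $\mc L$. We obtain a tower
\[\mc C_{\mc L}\supseteq\mc C^{(s)}_{\mc L}\to\dots\to\mc C^{(0)}_{\mc L}=\mc C'_{\mc L},\]
and the inductive hypothesis applies to $\mc C'$. The $j$-th step is a torsor under the pullback of a vector bundle $\mc V_j$ on $\mc C'_{\mc L}$. The bundle $\mc V_j$ is a quotient of the pullback of the bundle $\mc N_j$ on $Y$ associated to $\mathfrak n_j$. Scalars act trivially on $\mathfrak n_j$, so $\mc N_j$ does not depend on $\mc L$.

Take $m\ge1$ large enough for $\mc C'$, with $m\ge h^1(\mc N_j)$ for all $j$. Take $\deg\mc L$ large enough that $\Sec^m(\mc C'_{\mc L})$ is rational. By Lemma~\ref{general}(\ref{general b}), the conditions $H^1(\tau^*\mc V_j)=0$ define a dense open subset $S_0\subseteq\Sec^m(\mc C'_{\mc L})$. Let $S_j\subseteq\Sec(\mc C^{(j)}_{\mc L})$ be its preimage. By cohomology and base change, $S_j\to S_{j-1}$ is a torsor under a vector bundle, with fibers $H^0(\tau^*\mc V_j)$. Such torsors are Zariski locally trivial, so $S_s$ is rational.

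We claim that $S_s\cap\Sec^m(\mc C_{\mc L})$ is dense in $\Sec^m(\mc C_{\mc L})$. By Lemma~\ref{general}(\ref{general a}), the open subset $\Sec^m(\mc C^{(s)}_{\mc L})$ is dense. It maps into $\Sec^m(\mc C'_{\mc L})$, because the map on relative tangent bundles is surjective. The claim now follows from Lemma~\ref{general}(\ref{general b}) applied to $\mc C^{(s)}_{\mc L}$. So $\Sec^m(\mc C_{\mc L})$ is rational provided that it is non-empty.

To check non-emptiness we may assume that $L$ is algebraically closed. Fix an effective divisor $D_0$ of degree $m+g$, and an integer $m'\ge m$ with $m'\ge h^1(\mc N_j(-D_0))$ for all $j$. For $\deg\mc L$ large, $\Sec^{m'}(\mc C'_{\mc L})$ is non-empty by induction. By Lemma~\ref{general}(\ref{general b}), it contains a section $\tau$ with $H^1(\tau^*\mc V_j(-D_0))=0$ for all $j$. If $\deg D\le m$, then $D_0-D$ is linearly equivalent to an effective divisor, and hence $H^1(\tau^*\mc V_j(-D))=0$. In particular $\tau$ lifts to a section $\sigma$ of $\mc C^{(s)}_{\mc L}$. The bundle $\sigma^*T$ is a successive extension of $\tau^*T_{\mc C'_{\mc L}/Y}$ and the bundles $\tau^*\mc V_j$. So $\sigma$ is $m$-free.
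\end{proof}

\subsection{Determinants}

Let $\mc E$ be a vector bundle of rank $n\ge2$ on $Y$. Let $s_1,s_2$ be non-zero sections of a line bundle $\mc M$, having no common zero. For a line bundle $\mc L$, put $H=\Hom(\mc E,\mc E\otimes\mc L)$ and consider the map
\[f:H^2\to H^0(\mc M\otimes\mc L^{n}),\qquad f(x,y)=s_1\det x-s_2\det y.\]
Let $Z\subset H^2$ be the subscheme given by $f(x,y)=0$ and $\det x\ne0$.

A subbundle $\mc E'\subset\mc E$ of corank one defines a subspace $H'=\Hom(\mc E/\mc E',\mc E\otimes\mc L)$ of $H$. The determinant is linear in each column, so $f$ is affine linear on each coset of $(H')^2$. Let $Z(\mc E')\subseteq Z$ be the open subset of points lying in a coset on which $f$ is surjective.

\begin{prop}\label{det}
Let $\mc E'$ and $\mc E''$ be subbundles of corank one. If $\deg\mc L$ is sufficiently large, then $Z(\mc E')$ and $Z(\mc E'')$ are rational over $L$, and they intersect.
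\end{prop}

\begin{proof}
Define the open subset $\tilde Z(\mc E')\subseteq f^{-1}(0)$ in the same way, omitting the condition $\det x\ne0$. It is a torsor under a vector bundle over an open subset of $(H/H')^2$, so it is rational if it is non-empty. It therefore suffices to show that $\tilde Z(\mc E')$ and $\tilde Z(\mc E'')$ have a common point, and that $\det x$ is not identically zero on $\tilde Z(\mc E')$. For this we may assume that $L$ is algebraically closed.

Let $\mc I=\mc J^{\oplus(n-1)}$, where $\mc J$ is a line bundle of large degree. For $a:\mc E\to\mc I$, write $\Delta_a$ for the determinant of $a|_{\mc E'}$. Choose $a$ general, and then $b:\mc E\to\mc I$ general. Since $\mc E^\vee\otimes\mc I$ is globally generated, $s_1\Delta_a$ and $s_2\Delta_b$ are then non-zero and have no common zero. They are sections of $\mc D=\mc M\otimes\det\mc I\otimes(\det\mc E')^{-1}$. For $\deg\mc L$ large, choose an embedding $\iota:\mc I\to\mc E\otimes\mc L$ as a subbundle, and set $(x,y)=(\iota a,\iota b)$. Both determinants vanish, so $f(x,y)=0$.

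Put $\ell=\mc E/\mc E'$ and $\mc F=\ell^{-1}\otimes\mc E\otimes\mc L$, so that $H'=H^0(\mc F)$. For $u\in H'$ we have $\det(x+u)=\Delta_a\bar u$, where the bar denotes reduction modulo $\ell^{-1}\otimes\mc I$. So on the coset of $(x,y)$, the map $f$ is the composition
\[H^0(\mc F)^2\xrightarrow{(s_1\Delta_a,\,-s_2\Delta_b)}H^0(\mc F\otimes\mc D)\longrightarrow H^0\bigl(\mc F/(\ell^{-1}\otimes\mc I)\otimes\mc D\bigr)=H^0(\mc M\otimes\mc L^n).\]
The second map is surjective if $H^1(\ell^{-1}\otimes\mc I\otimes\mc D)=0$, which holds for $\deg\mc J$ large. The first is surjective if $H^1(\mc F\otimes\mc D^{-1})=0$, which holds for $\deg\mc L$ large once $\mc J$ is fixed. Thus $(x,y)\in\tilde Z(\mc E')$. The same choices work for $\mc E''$, so this is a common point.

Finally, for $\deg\mc L$ large there is $h\in H^0(\mc F\otimes\mc D^{-1})$ with $\bar h\neq0$. The point $(x+s_2\Delta_bh,\ y+s_1\Delta_ah)$ lies in $\tilde Z(\mc E')$, and its first entry has determinant $s_2\Delta_a\Delta_b\bar h\ne0$.
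\end{proof}

\section{Rational varieties over semi-global fields}\label{patching}

We return to the semi-global field $F$, and recall the patching set-up of \cite{HH10} and \cite{HHK15}. Let $\ms X$ be a regular projective model of $F$ over $\OK$, and let $t$ be a uniformizer of $\OK$. Let $\mc P$ be a finite set of closed points that meets each component of the reduced closed fiber and contains all of its non-regular points. Let $\mc U$ be the set of components of the complement of $\mc P$ in the closed fiber. For a closed point $P$, let $F_P$ be the fraction field of the complete local ring at $P$. For $U\in\mc U$, let $F_U$ be the fraction field of the $t$-adic completion of the ring of functions that are regular along $U$. Each branch $\wp$ of the closed fiber at a point $P\in\mc P$ lies on some $U\in\mc U$, and defines a complete discretely valued field $F_\wp$ containing $F_P$ and $F_U$. We call the fields $F_\nu$, $\nu\in\mc P\cup\mc U$, a \emph{system of patches}.

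The next result is a variant of the factorization theorem of \cite[Sections~2 and~3]{HHK09}.

\begin{prop}\label{patch}
Let $Z$ be a quasi-projective $F$-scheme, and fix a system of patches. For each $\nu\in\mc P\cup\mc U$, let $Z_\nu\subseteq Z_{F_\nu}$ be an open subscheme that is rational over $F_\nu$. Suppose that $Z_P$ and $Z_U$ intersect over $F_\wp$ whenever $\wp$ is a branch at $P$ on $U$. Then $Z(F)\ne\emptyset$.
\end{prop}

\begin{proof}
Each $Z_\nu$ is geometrically irreducible. So after shrinking, which preserves the hypothesis, we may assume that it is an open subset of an affine space.

By \cite[Proposition~3.3]{HHK15}, there is a finite morphism $\ms X\to\mathbb P^1_{\OK}$ for which $\mc P$ is the preimage of the closed point $\infty$. Let $F_1,F_2,F_0$ be the fields attached to the point $\infty$, to its complement in the closed fiber of $\mathbb P^1_{\OK}$, and to the branch at $\infty$. By \cite[Lemma~6.2]{HH10}, tensoring $F$ over $K(x)$ with these fields gives $\prod F_P$, $\prod F_U$ and $\prod F_\wp$ respectively.

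Let $Z'$ be the Weil restriction of $Z$ to $K(x)$. The product of the Weil restrictions of the $Z_P$ is an open subscheme $Z_1\subseteq Z'_{F_1}$, and the $Z_U$ similarly give $Z_2\subseteq Z'_{F_2}$. These have open immersions $\phi_i:Z_i\to\mathbb A^n_{F_i}$. They intersect over $F_0$, because each intersection $Z_P\cap Z_U$ has an $F_\wp$-point. It suffices to find a $K(x)$-point on $Z'$.

The valuation ring of $F_0$ consists of the series $\sum_{i\in\Z}a_ix^i$ with $a_i\in\OK$ and $a_i\to0$ as $i\to+\infty$. The field $F_1$ is the fraction field of $\OK[[x^{-1}]]$, and is dense in $F_0$. The field $F_2$ is the fraction field of the complete subring $R_2$ of series with no negative terms. Discarding the negative terms is a $K$-linear projection $\pi:F_0\to R_2[1/t]$ with $|\pi(a)|\le|a|$ and $\ker\pi\subset F_1$. By \cite[Proposition~6.3 and Theorem~6.4]{HH10},
\[F_1\cap F_2=K(x),\qquad \GL_n(F_0)=\GL_n(F_1)\GL_n(F_2).\]

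Consider the map $\psi=\phi_1\circ\phi_2^{-1}$, which is an open immersion on the open subset $\phi_2(Z_1\cap Z_2)$ of $\mathbb A^n_{F_0}$. Since $F_2$ is infinite, after translating $\phi_2$ by an element of $F_2^n$ we may assume that this subset contains $0$. Factor the Jacobian matrix of $\psi$ at $0$ as $A_1A_2$ with $A_i\in\GL_n(F_i)$. Replacing $\phi_1$ by $A_1^{-1}\phi_1$ and $\phi_2$ by $A_2\phi_2$, we may write
\[\psi(u)=b+u+h(u),\]
where $h$ vanishes to order at least two at $0$. Choose $0<\epsilon<1$ so small that the ball $|u|\le\epsilon$ in $F_0^n$ lies in $\phi_2(Z_1\cap Z_2)$, and that $|h(u)-h(u')|\le\frac12|u-u'|$ on this ball. Translating $\phi_1$ by an element of $F_1^n$ does not change $h$. So by density we may assume that $|b|\le\epsilon$.

The map $u\mapsto-\pi(b+h(u))$ is now a contraction of the complete space $\{u\in R_2^n:|u|\le\epsilon\}$. Its fixed point $u$ satisfies $\pi(\psi(u))=0$, so $\psi(u)\in F_1^n$. The point $\phi_2^{-1}(u)=\phi_1^{-1}(\psi(u))$ of $Z'(F_0)$ is thus defined over both $F_2$ and $F_1$. Hence it is defined over $F_1\cap F_2=K(x)$.
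\end{proof}

Call a property of field extensions of $F$ \emph{spreadable} if it satisfies the following condition: whenever $L$ has the property, there is a smooth $F$-variety $T$ with $T(L)\ne\emptyset$ such that every $L'$ with $T(L')\ne\emptyset$ has the property. Such a property passes to overfields. For $v\in\Sigma_F$ it also passes from $F_v$ to $F_v^h$, because $T(F_v^h)$ is dense in $T(F_v)$; see \cite[Proposition~3.5.2]{GGM}. The argument for the next lemma is that of \cite{HHKP}.

\begin{lemma}\label{spread}
If a spreadable property holds for $F_v$ for all $v\in\Sigma_F$, then it holds for all the fields in some system of patches.
\end{lemma}

\begin{proof}
Call a closed point $P$ of a regular model \emph{bad} if $F_P$ does not have the property. Let $v$ be the valuation of a component of the closed fiber. By \cite[Proposition~5.8]{HHK15}, a variety with an $F_v$-point has an $F_U$-point for some dense affine open subset $U$ of that component. So some such $F_U$ has the property, as does $F_P\supset F_U$ for $P\in U$. Thus each regular model has only finitely many bad points, and it suffices to find a model that has none.

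Blow up all the bad points, and repeat. If this does not stop, K\"onig's lemma gives an infinite sequence of bad points $P_i$, each lying on the exceptional curve over the previous one. The union of their local rings is a valuation ring of $F$, by \cite[Lemma~12]{Abh56}. Its henselization is the union of the henselized local rings $\ms O^h_{P_i}$. The fraction field of this union contains $F_v^h$, where $v\in\Sigma_F$ is the rank one coarsening of the valuation, so it has the property. By spreadability, so does $\frf(\ms O^h_{P_i})\subset F_{P_i}$ for some $i$. This is a contradiction.
\end{proof}

\begin{cor}\label{borel}
Let $Z$ be the variety of Borel subgroups of a reductive group over $F$. If $Z(F_v)\ne\emptyset$ for all $v\in\Sigma_F$, then $Z(F)\neq\emptyset$.
\end{cor}

\begin{proof}
By the Bruhat decomposition, $Z$ is rational over any field over which it has a point. Apply Lemma~\ref{spread} and Proposition~\ref{patch}.
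\end{proof}

Away from small residue characteristics, this corollary also follows from \cite{GP23}.

\begin{prop}\label{topatches}
Let $G$ be split reductive, and let $\xi\in\Sha^1(E,G)$. Then $\xi$ extends to a $G$-torsor on $Y$, and there is a system of patches such that $\xi$ is trivial over each $F_\nu(Y)$.
\end{prop}

\begin{proof}
The class extends over a dense open subset of $Y$. It is trivial over the completion at each of the remaining points, so we can glue in trivial torsors there.

Next let $v\in\Sigma_F$. We show that $\xi$ is trivial over $F_v(Y)$, using Theorem~\ref{mehmeti}. Let $u$ be a valuation on $F_v(Y)$ as in that theorem. If $u$ is non-trivial on $E$, then its restriction lies in $\Sigma_E$, and so $\xi$ is trivial at $u$. Otherwise, $u$ is given by a closed point of $Y_{F_v}$ lying over the generic point of $Y$. The residue field of that point is finite over $F_v$ and contains $E$, so it contains $E_w$ for some $w\in\Sigma_E$. The torsor is therefore trivial at that point, and by Hensel's lemma it is trivial at $u$.

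By Lemma~\ref{spread}, it remains to check that triviality of $\xi$ over $L(Y)$ is a spreadable property of $L$. This holds for any $\xi\in H^1(E,G)$. A trivialization is defined over $F(T)(Y)$, for some smooth $F$-variety $T$ with $F(T)\subseteq L$. It extends over a dense open subset of $T\times Y$, and after shrinking $T$ this subset surjects onto $T$. It then specializes to a trivialization over $L'(Y)$ at each point of $T(L')$.
\end{proof}

\section{Local-global principles for torsors}\label{results}

\subsection{Local-global principles with respect to rank one valuations}\label{rankone}

We first combine the two previous sections.

\begin{prop}\label{flag}
Let $(G,\alpha)$ be admissible, with associated group $\Gamma$, and let $\xi\in\Sha^1(E,\Gamma)$. Then ${}_\xi(G/P_\alpha)$ has an $E$-point.
\end{prop}

\begin{proof}
By Proposition~\ref{topatches}, $\xi$ extends to a $\Gamma$-torsor on $Y$ that is generically trivial over each field $F_\nu$ in a system of patches. Let $\mc C$ be the associated bundle of cones. There are only finitely many patches. So by Proposition~\ref{rational} we can choose $m$, and then a line bundle $\mc L$ on $Y$, such that the $F$-scheme $Z=\Sec^m(\mc C_{\mc L})$ is rational over every $F_\nu$. It is quasi-projective, being locally closed in the space of sections of a vector bundle. Proposition~\ref{patch} gives a point of $Z(F)$. This is a section of $\mc C_{\mc L}$, and its value at the generic point of $Y$ gives the desired $E$-point.
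\end{proof}

\begin{thm}\label{algebras}
Let $A$ be a central simple $E$-algebra that splits over $E_w$ for all $w\in\Sigma_E$. Then
\begin{enumerate}
\item\label{algebras a} the index of $A$ is equal to its period;
\item\label{algebras b} the reduced norm $A^\times\to E^\times$ is surjective.
\end{enumerate}
\end{thm}

\begin{proof}
Let $n$ be the degree of $A$ and $r$ its period. For (\ref{algebras a}), we may assume $r<n$. For the pair $(A_{n-1},\alpha_r)$, the group $\Gamma$ is the image of $\GL_n$ in the $r$-th exterior power representation. It is a central extension of $\PGL_n$ by $\Gm$, and the coboundary of the class of $A$ is $r[A]=0$. So that class lifts to some $\xi\in H^1(E,\Gamma)$, which is locally trivial by Hilbert's Theorem~90. By Proposition~\ref{flag}, the $r$-th generalized Severi--Brauer variety of $A$ has an $E$-point. Hence the index divides $r$.

For (\ref{algebras b}), we may assume $n\ge2$. By Proposition~\ref{topatches}, $A$ extends to an Azumaya algebra $\mc A$ on $Y$, which over each field $F_\nu$ in a system of patches is the endomorphism algebra of a vector bundle $\mc E_\nu$. Choose a subbundle $\mc E'_\nu\subset\mc E_\nu$ of corank one. Given $\lambda\in E^\times$, write $\lambda=s_2/s_1$, where $s_1,s_2$ are sections of a line bundle on $Y$ without common zeros. For a line bundle $\mc L$ on $Y$, consider the $F$-scheme
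\[Z=\{(x,y)\in H^0(\mc A\otimes\mc L)^2\ :\ s_1\Nrd x=s_2\Nrd y\ne0\}.\]
Over $F_\nu$ this is the scheme of Proposition~\ref{det}, and we put $Z_\nu=Z(\mc E_\nu')$. Over a branch field $F_\wp$, the bundles $\mc E_P$ and $\mc E_U$ differ by a line bundle, compatibly with the identifications of their endomorphism algebras with $\mc A$. So there $Z_P$ and $Z_U$ are defined by two subbundles of one vector bundle. For $\deg\mc L$ large, Proposition~\ref{det} thus verifies the hypotheses of Proposition~\ref{patch}. A point $(x,y)\in Z(F)$ gives $\lambda=\Nrd(xy^{-1})$.
\end{proof}

\begin{prop}\label{levi}
Every split reductive group $G$ has a standard Levi subgroup $M$, all of whose simple factors are of type $A$, such that $\Sha^1(E,M)\to\Sha^1(E,G)$ is surjective.
\end{prop}

\begin{proof}
We first claim that a split adjoint simple group $H$ not of type $A$ has a proper standard parabolic subgroup $P$ such that ${}_\xi(H/P)$ has an $E$-point for all $\xi\in\Sha^1(E,H)$.

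Unless $H$ has type $B_2$ or $G_2$, it appears in one of the admissible pairs
\[(B_n,\alpha_1),\ (C_n,\alpha_2),\ (D_n,\alpha_2),\ (E_6,\alpha_2),\ (E_7,\alpha_1),\ (E_8,\alpha_8),\ (F_4,\alpha_1).\]
In each of these $\omega_\alpha$ lies in the root lattice. So $H$ maps to $\Gamma$, and the claim follows from Proposition~\ref{flag}.

In type $G_2$, the class $\xi$ corresponds to a locally hyperbolic $3$-fold Pfister form. Its pure part defines a locally trivial torsor under the split group $\SO_7$, so it is isotropic by the case $B_3$. Hence the Pfister form is hyperbolic, and $\xi$ is trivial.

In type $B_2$, the class $\xi$ corresponds to a locally split $5$-dimensional quadratic form $q$ with $q\perp\langle-1\rangle\in I^2(E)$. The Clifford invariant of this Albert form is locally trivial, so it has index at most $2$ by Theorem~\ref{algebras}(\ref{algebras a}). By Albert's theorem \cite[Chapter~III]{Lam}, the form $q\perp\langle-1\rangle$ is isotropic. So $q\cong\langle1\rangle\perp q'$, where $q'$ is similar to a $2$-fold Pfister form. Thus $q$ is a neighbor of a $3$-fold Pfister form. That form is locally hyperbolic, and hence hyperbolic by the case $G_2$. So $q$ is isotropic, and the claim is proved.

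Now suppose that $G$ has an adjoint simple quotient $H$ not of type $A$. Let $M_1$ be the standard Levi subgroup of the preimage of $P$ in $G$. By the claim, each class in $\Sha^1(E,G)$ comes from a class in $H^1(E,M_1)$. That class is locally trivial, since $H^1(E_w,M_1)\to H^1(E_w,G)$ is injective. We conclude by induction on the semisimple rank.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a split semisimple group, and let $\mu$ be the kernel of its simply connected cover $\tilde G\to G$. Then the coboundary map
\[\delta:\Sha^1(E,G)\to\Sha^2(E,\mu)\]
is a bijection. In particular, $\Sha^1(E,G)$ is trivial if $G$ is simply connected.
\end{thm}

\begin{proof}
For injectivity, take $M$ as in Proposition~\ref{levi}, and let $\tilde M\subseteq\tilde G$ be its preimage. The derived group of $\tilde M$ is a product of special linear groups, and the quotient by it is a split torus. Two classes in $\Sha^1(E,G)$ with the same image under $\delta$ lift to classes $\eta,\eta'\in\Sha^1(E,M)$ with the same coboundary in $H^2(E,\mu)$. After twisting by $\eta$, the class $\eta'$ therefore comes from $H^1(E,{}_\eta\tilde M)$; see \cite[I.5.7]{Serre}. The group ${}_\eta\tilde M$ is an extension of a split torus by a product of groups $\SL_1(A_i)$, where each algebra $A_i$ is locally split. By Theorem~\ref{algebras}(\ref{algebras b}), the sets $H^1(E,\SL_1(A_i))=E^\times/\Nrd(A_i^\times)$ are trivial. So $H^1(E,{}_\eta\tilde M)$ is trivial, and $\eta'=\eta$.

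For surjectivity, let $I$ be the set of simple roots $\alpha$ such that $\omega_\alpha$ is not in the root lattice. In type $A_n$ this is the set of all simple roots. In the other types, the indices of its elements are as follows: $n$ in $B_n$; the odd indices in $C_n$; the odd indices together with $n-1$ and $n$ in $D_n$; $1,3,5,6$ in $E_6$; $2,5,7$ in $E_7$; and none in $E_8$, $F_4$, $G_2$. So the semisimple subgroup $H\subseteq\tilde G$ with simple roots $I$ is a product $\prod\SL_{n_i}$. An element $z$ of the maximal torus of $\tilde G$ is equal to $\prod_\alpha\alpha^\vee(\omega_\alpha(z))$. If $z$ is central, the factors with $\alpha\notin I$ are trivial. Hence $\mu$ is contained in the center $Z_H=\prod\mu_{n_i}$ of $H$.

Let $\theta\in\Sha^2(E,\mu)$. By Theorem~\ref{algebras}(\ref{algebras a}), its image in $H^2(E,\mu_{n_i})$ is the class of an algebra of degree $n_i$. So its image in $H^2(E,Z_H)$ is the coboundary of a class in $H^1(E,H/Z_H)$. That class lifts to some $\eta\in H^1(E,H/\mu)$, because $\theta$ maps to zero in $H^2(E,Z_H/\mu)$. The difference $\theta-\delta(\eta)$ maps to zero in $H^2(E,Z_H)$, so it is the coboundary of a class in $H^1(E,Z_H/\mu)$. Acting on $\eta$ by this class, we may assume that $\delta(\eta)=\theta$. Over each $E_w$, the class $\eta$ then comes from $H^1(E_w,H)$, which is trivial. So the image of $\eta$ in $H^1(E,G)$ is a locally trivial class with coboundary $\theta$.
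\end{proof}

\begin{cor}\label{quasisplit}
If $H$ is a quasi-split simply connected semisimple group over $E$, then $\Sha^1(E,H)$ is trivial.
\end{cor}

\begin{proof}
Finite extensions of $E$ are fields of the same kind. So by Shapiro's lemma we may assume that $H$ is absolutely almost simple. By Theorem~\ref{main}, it suffices to map $H$ to a split simply connected group $G$ in such a way that $H^1(E,H)\to H^1(E,G)$ has trivial kernel. Only the outer types need an argument.

In type ${}^2D_n$ we have $H=\Spin(q)$ with $q$ isotropic. Take $G=\Spin(q\perp-q)$, and use Witt cancellation and the surjectivity of the spinor norm of $q$. In type ${}^2A_n$ we have $H=\SU(h)$, for a hermitian form $h$ over a quadratic extension. Take $G=\Spin(q\perp-q)$, where $q$ is the trace form of $h$. Hermitian forms are determined by their trace forms, and the determinant of the unitary group of $h$ takes every value of norm one. So the kernel is again trivial.

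In types ${}^2E_6$, ${}^3D_4$ and ${}^6D_4$, take $G$ of type $E_8$. Its root system contains $E_6\times A_2$ and $D_4\times D_4$. In each case the group of diagram automorphisms of the first factor embeds in the Weyl group of $E_8$, acting diagonally on the two factors. By \cite{Gil04} and \cite{Rag04}, every homomorphism from $\Gal(\bar E/E)$ to this Weyl group is the type of a maximal $E$-torus of $G$. Apply this to the Galois action on the Dynkin diagram of $H$. The root groups of the first factor then generate a quasi-split subgroup isomorphic to $H$, of Dynkin index one. So a class that becomes trivial in $H^1(E,G)$ has trivial Rost invariant. For these groups $H$, the Rost invariant has trivial kernel \cite{Gar01}.
\end{proof}

\subsection{Local-global principles with respect to discrete valuations}\label{discrete}

The following lemma is a form of the fixed point criterion for loop torsors (see \cite{Gil23} and \cite{GP23}). We include the proof because its construction is needed again below.

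\begin{lemma}\label{loop}
Let $R$ be a henselian regular local ring with fraction field $L$ and regular parameters $x_1,\dots,x_r$, where $r\ge1$. Let $w$ be the valuation on $L$ given by the order of vanishing at the maximal ideal. Let $G$ be split semisimple, and let $S\subset G_R$ be a finite \'etale subgroup whose order is invertible in $R$. Let $\xi\in H^1(L,G)$ be induced by an $S$-torsor over $R[1/x_1\cdots x_r]$. If $\xi$ is trivial over $L_w$, then it is trivial.
\end{lemma}

\begin{proof}
By Abhyankar's lemma \cite[XIII.5]{SGA1}, the $S$-torsor is split by a ring $R'=R_1[x_1^{1/n},\dots,x_r^{1/n}]$. Here $n$ is invertible in $R$, and $R_1$ is a finite \'etale local Galois extension of $R$ over which $S$ and $\mu_n$ are constant. Let $\kappa\subseteq\kappa_1$ be the residue fields of $R$ and $R_1$. The Galois group of $\frf(R')/L$ is $\Delta=I\rtimes\Gal(R_1/R)$, where $I=\mu_n(R_1)^r$. So $\xi$ is given by a cocycle $c:\Delta\to G(R_1)$.

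Let $X=G/B$, and let $\gamma\in\Delta$ act on points of $X$ by $z\mapsto c_\gamma\gamma(z)$. The subgroup $I$ acts on $X_{R_1}$ by $R_1$-automorphisms, and its order is invertible. So the fixed scheme $X_{R_1}^I$ is smooth over $R_1$. It descends to a smooth projective $R$-scheme $X_0$ with $X_0(R)=X(R_1)^\Delta$ and $X_0(\kappa)=X(\kappa_1)^\Delta$.

The residue field of $w$ is $\kappa(x_2/x_1,\dots,x_r/x_1)$. Compose $w$ with the lexicographic monomial valuation on this field. This gives a valuation on $L_w$ that dominates $R$ and has residue field $\kappa$, and whose value group is freely generated by the values of the $x_i$. Comparing residue degree and ramification index with $|\Delta|$, we see that $L'=R'\otimes_RL_w$ is a field, and that this valuation extends uniquely to $L'$, with residue field $\kappa_1$. Since $X$ is proper, there is a $\Delta$-equivariant specialization map $X(L')\to X(\kappa_1)$.

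By hypothesis $X(L')^\Delta={}_\xi X(L_w)$ is non-empty. Hence so is $X_0(\kappa)$, and by Hensel's lemma so is $X_0(R)$. Thus ${}_\xi X$ has an $L$-point, and $\xi$ is trivial.
\end{proof}

\begin{lemma}\label{compare}
Let $G$ be split semisimple, and assume that $p$ does not divide the order of its Weyl group. Let $\xi\in H^1(E,G)$. Let $E'\supseteq E$ be a field with a henselian valuation $w'$, of any rank, that is non-trivial on $E$ and whose valuation ring contains $\OK$. Then there is some $w\in\Omega_E$ such that triviality of $\xi$ over $E_w$ implies triviality over $E'$. If $w'$ is non-trivial on $F$, then $w$ may be taken non-trivial on $F$.
\end{lemma}

\begin{proof}
By \cite{CGR}, there is a finite flat subgroup $S\subset G_\Z$ such that $H^1(L,S)\to H^1(L,G)$ is surjective for all fields $L$, and such that each prime factor of the order of $S$ divides the order of the Weyl group. So $S$ is \'etale of invertible order over $\OK$, and $\xi$ is induced by an $S$-torsor.

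By resolution of singularities for arithmetic threefolds (\cite{CP19}, \cite{CJS}), there is a regular proper model $\ms Y$ of $E$ over $\OK$ such that this $S$-torsor extends over the complement of a strict normal crossings divisor. We may assume that $\ms Y$ maps to a model $\ms X$ of $F$. Let $P\in\ms Y$ be the center of $w'$, which is not the generic point. Let $w\in\Omega_E$ be the valuation of the exceptional divisor of the blow-up at $P$. The field $E'$ contains $\ms O^h_{\ms Y,P}$, so the first assertion follows from Lemma~\ref{loop}. If $w'$ is non-trivial on $F$, then $P$ does not lie over the generic point of $\ms X$, and so $w$ is non-trivial on $F$.
\end{proof}

\begin{thm}\label{divisorial}
Let $G$ be split semisimple with fundamental group $\mu$, and assume that $p$ does not divide the order of its Weyl group. Then $\Sha^1_E(E,G)=\Sha^1(E,G)$ and $\Sha^2_E(E,\mu)=\Sha^2(E,\mu)$. Hence $\delta:\Sha^1_E(E,G)\to\Sha^2_E(E,\mu)$ is a bijection.
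\end{thm}

\begin{proof}
The first equality follows from Lemma~\ref{compare}. The group $\mu$ is a product of groups $\mu_n$. So for the second equality, consider a class $\theta\in\Br(E)$ that is trivial at all valuations in $\Omega_E$. Let $w\in\Sigma_E$ have center $P$ on a regular proper model $\ms Y$. By purity \cite{Ces}, $\theta$ lies in $\Br(\ms O_{\ms Y,P})$. Its value at $P$ vanishes over the function field of the exceptional divisor of the blow-up at $P$. That field is purely transcendental over $\kappa(P)$, so the value is zero. Hence $\theta$ vanishes over $\ms O^h_{\ms Y,P}\subset E_w$. The last assertion is now Theorem~\ref{main}.
\end{proof}

For the overfields $F_v(Y)$, we must also deal with the valuations on $E$ that are trivial on $F$.

\begin{lemma}\label{laurent}
Let $L$ be a semi-global field over $K$, and let $G$ be split, semisimple and simply connected. If $\xi\in H^1(L((z)),G)$ is trivial over $L_u((z))$ for all $u\in\Sigma_L$, then $\xi$ is trivial.
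\end{lemma}

\begin{proof}
Since $L$ has characteristic zero, \cite{CGR} puts us in the situation of Lemma~\ref{loop}, with $R=L[[z]]$ and $R_1=L_1[[z]]$. We keep the notation of its proof. The cocycle $c$ takes values in $G(L_1)$, and $I=\mu_n(L_1)$ is cyclic. Let $Z$ be the closed fiber of $X_0$. Its construction commutes with extension of $L$. So that proof shows that $Z(L_u)\neq\emptyset$ for all $u$, and that it suffices to find an $L$-point on $Z$.

The restriction of $c$ to $I$ is a homomorphism, and the geometric points of $Z$ are the Borel subgroups $B'$ that contain $c(I)$. The centralizer $H$ of $c(I)$ is connected and reductive, because $G$ is simply connected \cite[Theorem~8.1]{Ste68}. It descends to $L$ under the twisted action. Each $B'$ has the split maximal torus $T$ of $G$ as a canonical quotient, and so defines a homomorphism $\tau_{B'}:\mu_n\to B'\to T$.

The subgroup $c(I)\subset B'$ lies in a maximal torus of $B'$, so the pair $(B',c|_I)$ is conjugate under $G$ to $(B,\tau_{B'})$. Hence each non-empty fiber of the map $B'\mapsto\tau_{B'}$ is a single $H$-orbit. These fibers are therefore the geometric components of $Z$, and each is identified with the variety of Borel subgroups of $H$ by $B'\mapsto B'\cap H$.

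For $\gamma\in\Gal(\bar L/L)$ and $\zeta\in I$, the cocycle relation gives $c_{\gamma(\zeta)}=c_\gamma\,\gamma(c_\zeta)\,c_\gamma^{-1}$. So the map $B'\mapsto\tau_{B'}$ is Galois equivariant. Since $T$ is split, the Galois action on $\Hom(\mu_n,T)$ is trivial. Thus each geometric component of $Z$ is defined over $L$, and $Z$ is a disjoint union of copies of the variety of Borel subgroups of $H$. By Corollary~\ref{borel}, it has an $L$-point.
\end{proof}

\begin{thm}\label{katotype}
Let $G$ be split, semisimple and simply connected, and assume that $p$ does not divide the order of its Weyl group. Then the map
\[H^1(F(Y),G)\to\prod_{v\in\Omega_F}H^1(F_v(Y),G)\]
has trivial kernel.
\end{thm}

\begin{proof}
Let $\xi$ be in the kernel. By Theorem~\ref{divisorial}, it suffices to show that $\xi$ is trivial over $E_w$ for each $w\in\Omega_E$.

Suppose first that the restriction $v$ of $w$ to $F$ is non-trivial. Then $v$ is divisorial \cite[Lemma~4.5]{HKP}, so $\xi$ is trivial over $F_v(Y)$. By spreadability it is trivial over $F_v^h(Y)=F_v^h\otimes_FE$, which embeds in $E_w$.

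Now suppose that $w$ is trivial on $F$. Then $E_w\cong L((z))$ as $F$-algebras, for a finite extension $L/F$. For $u\in\Sigma_L$, the field $L_u((z))$ is henselian for the composition of the $z$-adic valuation with $u$, and this valuation is non-trivial on $F$. By Lemma~\ref{compare} and the first case, $\xi$ is trivial over $L_u((z))$. By Lemma~\ref{laurent}, it is trivial over $E_w$.
\end{proof}

\begin{cor}
Assume that $p\ne2$, and let $q$ be a quadratic form whose class lies in $I^3(E)$. If $q$ is hyperbolic over $F_v(Y)$ for all $v\in\Omega_F$, or over $E_w$ for all $w\in\Omega_E$, then $q$ is hyperbolic.
\end{cor}

\begin{proof}
After adding hyperbolic planes, $q$ comes from a class $\xi$ of the split group $\Spin_{2n}$ with $n\ge3$. Over any extension field, $\xi$ is trivial if and only if $q$ is hyperbolic. Since $q$ can be diagonalized, $\xi$ comes from the preimage $S\subset\Spin_{2n}$ of the diagonal subgroup of $\SO(\langle1,-1,\dots,1,-1\rangle)$. This is a finite \'etale $2$-group over $\OK$. The hypothesis on $p$ in Theorems~\ref{divisorial} and~\ref{katotype} was used only to supply such a subgroup in Lemma~\ref{compare}. So their proofs apply to $\xi$.
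\end{proof}

\begin{rem}
Simple connectedness is needed in Theorem~\ref{katotype}, even when $Y=\mathbb P^1$. In that case $\Sha^1(E,G)$ is trivial for every split semisimple group $G$, by Example~\ref{line} and Theorem~\ref{main}. But the same example shows that $\Sha^1_F(E,\PGL_n)$ is non-trivial for some $n$.
\end{rem}

\end{document}
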